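\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{myclaim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\SPH}{\mathrm{SPH}}
\newcommand{\NLIN}{\mathrm{NLIN}}
\newcommand{\ULIN}{\mathrm{ULIN}}
\newcommand{\DLIN}{\mathrm{DLIN}}
\newcommand{\ModLIN}{\mathrm{Mod}_p\mathrm{LIN}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\inp}{\mathrm{in}}
\newcommand{\eps}{\varepsilon}

\title{On the Expressive Power of Unambiguous Multi-Stack Automata:\\
Separating Unambiguous from Nondeterministic Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nondeterministic real-time automata with several stacks accept the class $\NLIN$ of languages that multitape Turing machines accept in nondeterministic linear time. Paul, Pippenger, Szemer\'edi, and Trotter showed in 1983 that these automata cannot be determinized in linear time.

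In this paper, we show that they cannot even be made unambiguous. That is, $\ULIN\neq\NLIN$, which is the linear-time analogue of $\mathrm{UP}\neq\mathrm{NP}$. The separating language asks whether a given multiply nested word contains a sphere that is missing from a given list. For an absolute constant $c>0$, no machine accepts this language, or its complement, with a product of time and ambiguity in $O(n(\log\log\log n)^c)$. Moreover, the language cannot be decided within this time by counting accepting runs modulo a prime. In particular, $\NLIN$ is not contained in parity linear time.

All results are unconditional. They rest on a speed-up theorem: modulo a prime, the number of accepting runs of a machine is a weighted count of locally correct nested words that are much shorter than the runs.
\end{abstract}

\section{Introduction}

A basic question about any model of automata is how much it gains from nondeterminism. The question has two parts. One may ask for an equivalent deterministic automaton. Failing that, one may ask for an \emph{unambiguous} one, which still guesses but has at most one accepting run on each input. Both exist for finite automata and for visibly pushdown automata with one stack \cite{AM04}. For ordinary pushdown automata, neither needs to exist \cite{Parikh}. For polynomial-time Turing machines, these are the open problems of whether $\mathrm{NP}$ equals $\mathrm{P}$ and whether it equals $\mathrm{UP}$ \cite{Valiant}.

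Automata with several stacks lie between these cases. La Torre, Madhusudan, and Parlato \cite{LMP} studied their \emph{visible} version, where the input dictates the stack operations, and showed that it cannot be determinized. Bollig \cite{Bollig} proved that visibly pushdown automata with two stacks capture existential monadic second-order logic and are not closed under complementation. His main tool is an automaton that guesses the \emph{sphere} of a fixed radius around each position of a nested word, and he asks whether such guesses can be made unambiguously. The negative results in these papers depend on visibility: the simulating automaton must use the same stacks in the same way as the given one.

Once the simulating automaton may have any number of stacks and use them freely, the questions become questions of complexity theory. By a theorem of Book and Greibach \cite{BG}, nondeterministic real-time multi-stack automata accept exactly the class $\NLIN$ of nondeterministic linear time on multitape Turing machines. Paul, Pippenger, Szemer\'edi, and Trotter \cite{PPST} proved $\DLIN\neq\NLIN$, with a gap governed by $\log^* n$ (see also \cite{Santhanam}). Their proof speeds up \emph{deterministic} computations by alternation. It does not apply to unambiguous machines, whose guesses cannot be recomputed locally. To our knowledge, it has remained open whether the unambiguous class $\ULIN$ equals $\NLIN$.

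In this paper, we show that $\ULIN\neq\NLIN$. The hard language is a uniform version of Bollig's sphere test, in which the number of stacks, the radius, and a list of admissible spheres are part of the input. A nondeterministic machine finds an inadmissible sphere in linear time by guessing its center. We prove that every machine with bounded ambiguity needs superlinear time for this task, and so does every machine that counts its runs modulo a prime. Bollig's own question concerns a fixed radius and a fixed alphabet, and our result does not bear on it.

The key technique is a speed-up for \emph{counting}. We write the number of accepting runs as a sum of values of tensor networks, whose graphs are nested words. We then expand each network into a sum of networks with bounded nodes and far fewer wires. A term of the resulting sum is described by a short nested word, and its correctness can be read off from the spheres of that word. An unambiguous linear-time sphere test would therefore speed up all counting, which diagonalization forbids. The plan of combining a speed-up with diagonalization is that of \cite{PPST}.

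The algebraic idea behind the expansion comes from the recent subexponential algorithms for satisfiability by OpenAI and Anthropic \cite{OpenAI,Anthropic}; we follow the account of Gaspers \cite{Gaspers}. There, a pair of crossing wires is written as a sum of two parts, each of low rank across a different cut, and the nodes to be merged are chosen term by term. Our Lemma~\ref{lem:split} is an unbalanced variant of \cite[Lemma~8]{Gaspers}. Its proof uses polynomials in one-bit operators, an idea from OpenAI's work and O'Donnell's exposition of it (see \cite[Remark~9]{Gaspers}); sharper trade-offs of this kind are reported in \cite{Feng}. These methods have given subexponential simulations of nondeterministic machines \cite{SS} and superlinear lower bounds under a weak exponential time hypothesis \cite{DF}. What we add is a \emph{local} use of the expansion, in Sections~\ref{sec:round} and~\ref{sec:rounds}. It saves a fixed fraction of the wires whatever the degree of the graph, and the nesting structure allows us to repeat it at several scales while the nodes stay small. Our proofs use none of these recent results as a black box.

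\paragraph{Outline of the paper}
Section~\ref{sec:machines} introduces multi-stack automata, nested words, and networks. Section~\ref{sec:spheres} defines the separating language and shows that it is in $\NLIN$. In Section~\ref{sec:main}, we state the speed-up theorem and derive the lower bound from it. The speed-up theorem is proved in Section~\ref{sec:proof}. Section~\ref{sec:open} lists some open problems.

\section{Multi-Stack Automata}\label{sec:machines}

We write $[n]$ for $\{1,\dots,n\}$ and $\F_p$ for the field with $p$ elements. Logarithms are binary.

\subsection{Multi-Stack Automata and Ambiguity}

\begin{defi}
A \emph{multi-stack automaton}, or \emph{machine}, has a finite control, finitely many initially empty stacks, and a one-way input $w\$$, where $\$$ is an endmarker. A transition may read the next input symbol, and it may push onto, pop from, or test for emptiness one of the stacks. There is one initial state, and one final state without outgoing transitions. A run is \emph{accepting} if it reads all of $w\$$ and ends in the final state.
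\end{defi}

We let $\#M(w)$ be the number of accepting runs of $M$ on $w$. The machine \emph{accepts} the language $\{w\mid \#M(w)>0\}$. It runs in \emph{time} $t(n)$ if every accepting run on an input of length $n$ has at most $t(n)$ steps. We put no bound on the other runs, which only strengthens our lower bounds. It has \emph{ambiguity} $a(n)$ if $\#M(w)\le a(|w|)$ for all $w$, and it is \emph{unambiguous} if it has ambiguity $1$.

Two stacks simulate a tape, and a tape simulates a stack. Both simulations preserve the number of accepting runs and change the time by a constant factor. We may thus describe machines as multitape Turing machines. The classes $\NLIN$ and $\ULIN$ consist of the languages accepted in time $O(n)$ by arbitrary and by unambiguous machines, respectively.

Let $p$ be a prime. We say that $M$ \emph{decides $L$ modulo $p$} if $\#M(w)\equiv1 \pmod p$ for $w\in L$ and $\#M(w)\equiv0\pmod p$ for $w\notin L$. The languages decided modulo $p$ in time $O(n)$ form the class $\ModLIN$. Requiring only a nonzero residue for $w\in L$ gives the same class, since running $M$ repeatedly, $p-1$ times, yields $\#M(w)^{p-1}$ accepting runs.

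\begin{lem}\label{lem:closure}
Let $p$ be a prime and $t(n)\ge n$.
\begin{enumerate}
\item If $L$ is decided modulo $p$ in time $t(n)$, then its complement is decided modulo $p$ in time $O(t(n))$.
\item If $L$ is accepted in time $t(n)$ with ambiguity $a(n)\ge1$, then $L$ is decided modulo $p$ in time $O(a(n)t(n))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be the given machine. For (1), use a machine with $1+(p-1)\#M(w)$ accepting runs. For (2), store the input and simulate a nonempty sequence of accepting runs of $M$, checking that each is lexicographically larger than the previous one. After $k$ runs, the simulation may stop and accept, in one way if $k$ is odd and in $p-1$ ways if $k$ is even. An accepting run has $k\le a(n)$. The number of accepting runs is congruent to $\sum_{k\ge1}(-1)^{k+1}\binom{\#M(w)}{k}$, which is $1$ if $\#M(w)>0$ and $0$ otherwise.
\end{proof}

\subsection{Nested Words and Networks}

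A \emph{$K$-nested word} $W$ is a sequence $a_1\dots a_m$ of letters from
\[
\{\mathit{push}_s,\mathit{pop}_s\mid s\in[K]\}\cup\{\mathit{int}\}.
\]
For each stack $s$, the letters $\mathit{push}_s$ and $\mathit{pop}_s$ are matched like parentheses, and some may remain pending \cite{AM06,Bollig}. The \emph{graph} of $W$ has the positions $[m]$ as nodes. It has a \emph{successor edge} between $i$ and $i+1$ for each $i<m$, and a \emph{matching edge} for each matched pair. Its degree is at most $3$, and the matching edges of any one stack do not cross.

\begin{defi}
A \emph{network} of \emph{width} $u$ over $\F_p$ is a finite multigraph without loops. Its edges are called \emph{wires}, and each carries a value from $\{0,1\}^u$. Each node has a \emph{table}, which maps the values on its wires to $\F_p$. The \emph{value} $Z(N)$ of a network $N$ is the sum, over all assignments of values to the wires, of the product of the table entries.
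\end{defi}

We can \emph{merge} a set of nodes into one node. Its table is the product of their tables, summed over the values of the wires inside the set. These wires disappear, and the value of the network does not change.

\section{The Sphere Problem}\label{sec:spheres}

A \emph{labeled} $K$-nested word $Y$ carries a bit string at each position. We encode it position by position, using $2K+1$ bits for the letter, followed by the label and a separator. The length of this encoding is denoted by $|Y|$.

The \emph{$R$-sphere} around a position $i$ is the substructure induced by the positions at distance at most $R$ from $i$ in the graph. It retains the letters, the labels, both kinds of edges, and the center $i$. Unlike in \cite{Bollig}, it also retains the left-to-right order of its positions. We encode a sphere by listing its positions in this order, each with its letter, its label, and three flags. The flags say whether the position is the center, whether its successor is in the sphere, and whether it is matched with a position in the sphere. Since matching edges of one stack do not cross, the code determines the sphere.

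\begin{defi}
The language $\SPH$ consists of the strings
\[
1^R\,\#\,1^K\,\#\,\cS\,\#\,Y\,\#\,0^j
\]
of length at least $(R+1)K^2m$, where $R,K\ge1$, $\cS$ is a list of sphere codes, and $Y$ is a labeled $K$-nested word with $m$ positions that has an $R$-sphere not listed in $\cS$.
\end{defi}

We let $\Sigma$ be the fixed alphabet in which these strings are written. Note that the padding pays for searching the graph of $Y$, but not for scanning its labels repeatedly.

\begin{prop}\label{prop:upper}
The language $\SPH$ is accepted in time $O(n)$ with ambiguity $n$.
\end{prop}

\begin{proof}
The format and the length condition are checked in linear time, the latter by unary counting that stops when it exceeds $n$. The machine copies the letters of $Y$, without the labels, to a work tape of length $O(Km)$. It guesses a position and marks it. This is its only nondeterministic choice.

It then extends the marked set $R$ times by all neighbors. For each stack $s$, a scan from left to right carries marks from pushes to their matching pops by means of one auxiliary stack, and a scan from right to left carries them in the other direction. Successor edges take one more scan, and the flags are computed in the same way. This takes time $O((R+1)K^2m)=O(n)$.

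A single pass over $Y$ now writes out the code of the sphere. Comparing it with an entry of $\cS$ takes time linear in the length of that entry. The machine accepts if no entry agrees.
\end{proof}

\section{Unambiguous vs.\ Nondeterministic Linear Time}

\subsection{The Main Result}\label{sec:main}

Fix a prime $p$. A labeled nested word $Y$ with $m$ positions is \emph{weighted} if the label of each position $i$ begins with a pair $(c_i,z_i)$, where $c_i\in(\Sigma\cup\{\$\})^*$ and $z_i\in\F_p$. The pair is written in a fixed self-delimiting code of length $O(|c_i|+\log p)$ that is readable in linear time. We set
\[
\inp(Y)=c_1\cdots c_m,\qquad \wt(Y)=z_1\cdots z_m\in\F_p .
\]

A \emph{description} is a string $e=1^R\#1^K\#1^q\#\cS\#$ with $R,K\ge1$ and $q\ge(R+1)K^2$, where $\cS$ is a list of sphere codes. For $w\in\Sigma^n$, let $\Phi_e(w)$ be the sum of $\wt(Y)$ over all weighted $K$-nested words $Y$ such that
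\begin{enumerate}
\item[(i)] $\inp(Y)=w\$$, $\;|Y|\le n^2$, and $Y$ has at most $n^2/q$ positions, and
\item[(ii)] every $R$-sphere of $Y$ is listed in $\cS$.
\end{enumerate}

The following speed-up theorem is the core of the paper. It says that words of length $n^2$ suffice to count runs that are much longer than $n^2$.

\begin{prop}\label{prop:speedup}
There is an absolute constant $c>0$ such that $g(n)=(\log\log\log n)^c$ has the following property. Let $p$ be a prime, and let $M$ be a machine over $\Sigma$ that runs in time $O(n^2g(n))$. For every sufficiently large $n$, there is a description $e$ of length at most $n$ such that
\[
\#M(w)\equiv\Phi_e(w)\pmod p\qquad\text{for all } w\in\Sigma^n .
\]
\end{prop}

We postpone the proof and first derive the lower bound.

\begin{thm}\label{thm:main}
Let $g$ be as in Proposition~\ref{prop:speedup}. For no prime $p$ is $\SPH$ decided modulo $p$ in time $O(n\,g(n))$.
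\end{thm}

\begin{proof}
Suppose otherwise. By Lemma~\ref{lem:closure}(1), some machine $A$ decides the complement of $\SPH$ modulo $p$ in time $O(n\,g(n))$. We construct a machine $M$ that diagonalizes against all descriptions.

On an input $w$ of length $n$, the machine $M$ checks that $w=e\,0^j$ for a description $e=1^R\#1^K\#1^q\#\cS\#$, and rejects if not. It then either accepts at once or proceeds as follows. It guesses a string $Y$ of length at most $n^2$, each such string in exactly one way. It checks that $Y$ is a weighted $K$-nested word satisfying (i), and it computes $\wt(Y)\in\{0,\dots,p-1\}$. It then runs $A$ on
\[
I=1^R\,\#\,1^K\,\#\,\cS\,\#\,Y\,\#\,0^{n^2}.
\]
If $A$ accepts, then $M$ accepts in $\wt(Y)$ ways.

If $Y$ has $m$ positions, then $(R+1)K^2m\le qm\le n^2\le|I|$. Hence $I\notin\SPH$ if and only if $Y$ satisfies (ii). It follows that
\[
\#M(w)\equiv1+\Phi_e(w)\pmod p .
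\]
The checks take time $O(n^2)$, and $|I|=O(n^2)$. Thus $M$ runs in time $O(n^2g(n))$. The constant does not depend on $e$, since $M$ is one fixed machine that reads $R$, $K$, $q$, and $\cS$ from its input.

Now apply Proposition~\ref{prop:speedup} to $M$ and a large $n$. Let $e$ be the resulting description, and let $w=e\,0^{n-|e|}$. Then $\#M(w)$ is congruent both to $\Phi_e(w)$ and to $1+\Phi_e(w)$, a contradiction.
\end{proof}

Combining Theorem~\ref{thm:main} with Lemma~\ref{lem:closure} and Proposition~\ref{prop:upper}, we obtain the announced separations.

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item $\ULIN\ne\NLIN$, and $\NLIN\not\subseteq\ModLIN$ for every prime $p$.
\item If a machine accepts $\SPH$ or its complement in time $t(n)\ge n$ with ambiguity $a(n)\ge1$, then $a(n)\,t(n)$ is not in $O(n(\log\log\log n)^c)$.
\end{enumerate}
\end{cor}

By \cite{BG}, the language $\SPH$ is even accepted by a real-time multi-stack automaton. So there is such an automaton for which every equivalent linear-time machine, with any number of stacks or tapes, has unbounded ambiguity.

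\subsection{Proof of Proposition~\ref{prop:speedup}}\label{sec:proof}

Fix a prime $p$ and a machine $M$ with $K\ge1$ stacks. We first turn the runs of $M$ into networks of large width. We then remove all but an $\eps$-fraction of their wires, at the price of passing to a sum of networks. The choices that index this sum take few bits compared with the values on the wires, because their number does not depend on the width. Finally, we record the choices and the remaining wire values in a labeled nested word.

\subsubsection{From Runs to Networks}

\begin{lem}\label{lem:networks}
There is an integer $\kappa\ge30$, depending only on $M$, such that the following holds for every $h\ge1$. To each $K$-nested word $W=a_1\dots a_m$ and each sequence $\bar c=(c_1,\dots,c_m)$ of strings of length at most $h$, one can assign a network $N(W,\bar c)$ of width $u=\kappa h$ on the graph of $W$ such that
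\begin{enumerate}
\item the table at position $i$ depends only on $a_i$, $c_i$, and the kinds and directions of the edges at $i$, and
\item if the accepting runs of $M$ on $w$ have at most $t$ steps and $m_0\ge(K+1)\lceil t/h\rceil$, then
\[
\#M(w)\equiv\sum Z(N(W,\bar c))\pmod p,
\]
where the sum ranges over all $(W,\bar c)$ with $m\le m_0$ and $c_1\cdots c_m=w\$$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the classical linear speed-up \cite{HS}, keeping track of multiplicities. Let $M'$ be a weighted automaton with $K$ stacks whose stack symbols are blocks of $h$ stack symbols of $M$. A state of $M'$ holds a state of $M$, a counter modulo $K+1$, and one \emph{buffer} per stack. The buffer contains the top part of that stack of $M$, of length less than $3h$.

The automaton $M'$ works in phases of $K+1$ steps. Step $s\le K$ has weight $1$, reads no input, and adjusts buffer $s$. If the buffer has fewer than $h$ symbols, $M'$ pops a block and puts it below the buffer, unless it finds the stack empty. If the buffer has at least $2h$ symbols, $M'$ pushes its lowest $h$ symbols. Otherwise the step is internal. Afterwards, each buffer has fewer than $2h$ symbols, and it has at least $h$ symbols or holds the entire stack.

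Step $K+1$ is internal. It simulates $h$ steps of $M$ on the buffers, or fewer if $M$ reaches its final state, in which case $M'$ stops. It reads the input that $M$ reads in these steps. Its weight is the number of transition sequences of $M$ that read this input and cause the given change of state and buffers. Hence the accepting runs of $M'$ on $w$ have total weight $\#M(w)$, and those of nonzero weight have at most $(K+1)\lceil t/h\rceil$ steps.

For a suitable $\kappa$, the states and the stack symbols of $M'$ can be encoded by $\kappa h$ bits. Let successor edges carry states and matching edges carry blocks. The table at $i$ gives the weight, modulo $p$, of the corresponding step of $M'$, provided that this step has type $a_i$ and reads $c_i$. All other entries are $0$. At position $1$ we start from the initial state, and at position $m$ we sum over the final states. A pending push sums over the pushed block, and a pending pop finds the stack empty. Then $Z(N(W,\bar c))$ is the total weight of the accepting runs of $M'$ that follow $W$ and read $\bar c$.
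\end{proof}

\subsubsection{Splitting a Pair of Bundles}

Let $Q=512$. A \emph{bundle} is a sequence of $Q$ wires, and it carries $\lambda=Qu$ bits. Consider two bundles, one with ends $x$ and $y$, the other with ends $x'$ and $y'$. Together they impose the condition
\[
X(x,x',y,y')=[x=y]\cdot[x'=y'],\qquad x,x',y,y'\in\{0,1\}^\lambda .
\]
The \emph{rank} of a function of these four variables \emph{across} a partition into two pairs is the rank of the corresponding matrix. If it is at most $2^{ku}$, then the function can be replaced with two tables, one for each pair, joined by $k$ wires.

\begin{lem}\label{lem:split}
Let $u\ge30$. Over every field $\F$, we can write $X=U+V$ such that
\begin{enumerate}
\item $U$ has rank at most $2^{(Q/2)u}$ across $\{x,x'\}\mid\{y,y'\}$, and
\item $V$ has rank at most $2^{(2Q-1)u}$ across $\{x,y'\}\mid\{x',y\}$.
\end{enumerate}
\end{lem}

\begin{proof}
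View a function as a matrix with rows $(x,y')$ and columns $(x',y)$, that is, as an operator on $\F^{2^\lambda}\otimes\F^{2^\lambda}$. Then $X$ exchanges the two factors. The rank in (2) is the rank of the operator. The rank in (1) is the least number of operators of the form $B_1\otimes B_2$ that sum to it.

Let $\xi$ be an indeterminate, which is needed only in characteristic $2$. In $\F(\xi)^2\otimes\F(\xi)^2$, with standard basis $(b_{00},b_{01},b_{10},b_{11})$, put
\[
v=b_{01}-b_{10},\qquad v'=(1+\xi)b_{01}-b_{10},\qquad \tau=v'^{\top}v=2+\xi,\qquad P=\tau^{-1}vv'^{\top}.
\]
Then $P$ is an idempotent of rank $1$, and at $\xi=0$ the operator $I-\tau P$ exchanges the two bits. Let $P_i$ be $P$ acting on the $i$-th bits of both factors, and let $P_S=\prod_{i\in S}P_i$. The polynomial matrix
\[
X(\xi)=\prod_{i=1}^{\lambda}(I-\tau P_i)
\]
satisfies $X(0)=X$.

The $P_i$ commute. The sum of their joint eigenspaces on which exactly $j$ of them act as $1$ has dimension $\binom\lambda j3^{\lambda-j}$. On this space, $X(\xi)$ acts as $(1-\tau)^j$, and $\sum_{|S|=k}P_S$ acts as $\binom jk$.

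Let $k_0=\lambda/16=32u$. Call $j$ \emph{typical} if $|j-\lambda/4|\le\lambda/32$. The typical values are $k_0+1$ consecutive integers. The matrix $\bigl(\binom jk\bigr)$, with $j$ typical and $0\le k\le k_0$, has determinant $1$, as one sees by taking successive differences of rows. Hence there are $\gamma_0,\dots,\gamma_{k_0}\in\F[\xi]$ with $\sum_k\gamma_k\binom jk=(1-\tau)^j$ for all typical $j$. Set
\[
U(\xi)=\sum_{|S|\le k_0}\gamma_{|S|}P_S,\qquad V(\xi)=X(\xi)-U(\xi),
\]
and let $U$ and $V$ be the constant terms of their Laurent expansions at $\xi=0$. Then $X=U+V$.

The constant term of $\gamma_{|S|}P_S$ acts as the identity on the bits outside $S$. It is thus a sum of at most $4^{|S|}$ operators $B_1\otimes B_2$. With $\mathrm{H}$ the binary entropy function, the rank in (1) is therefore at most
\[
\sum_{k\le k_0}\binom\lambda k4^k\le2^{(\mathrm{H}(1/16)+1/8)\lambda}\le2^{\lambda/2}.
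\]

The operator $V(\xi)$ vanishes on the eigenspaces with typical $j$. By Hoeffding's inequality for the binomial distribution with parameters $\lambda$ and $1/4$, its rank $\rho$ satisfies
\[
\rho\le2e^{-2\lambda/32^2}\,4^\lambda=2e^{-u}4^\lambda .
\]
The entries of $\xi^{k_0}V(\xi)$ lie in the principal ideal domain $\F[[\xi]]$. So this matrix is a product of two matrices over $\F[[\xi]]$ with inner dimension $\rho$. Its coefficient of $\xi^{k_0}$, which is $V$, thus has rank at most $(k_0+1)\rho$. For $u\ge30$, we have $2(32u+1)e^{-u}\le2^{-u}$, which gives (2).
\end{proof}

For each $u$, we fix $U$ and $V$, together with factorizations that witness the two bounds. It matters below that the rank in (1) is less than $2^\lambda$, the number of values of a \emph{single} bundle.

\subsubsection{One Round}\label{sec:round}

Let $N$ be a network of width $u\ge30$ whose nodes are linearly ordered and partitioned into intervals, called \emph{cells}. Each wire is marked \emph{active} or \emph{passive}. Two distinct cells are \emph{adjacent} if an active wire joins them. Suppose that every node has at most $D\ge1$ wires and that every cell is adjacent to at most $d$ cells. We construct networks $N_\sigma$ whose nodes are the cells.

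\medskip\noindent
\textbf{Step 1: Hubs.} Going from left to right, we declare each cell to be a \emph{hub} or a \emph{non-hub}. We choose the status that maximizes the number of its active wires to earlier cells of the opposite status, and we prefer non-hub in case of a tie. Then at least half of the active wires between distinct cells join a hub and a non-hub.

For a cell $H$, let $i_H$ be the number of active wires inside $H$. If $H$ is a hub, let $w_H$ be the number of active wires between $H$ and non-hubs. A hub is \emph{busy} if $w_H>i_H$.

\medskip\noindent
\textbf{Step 2: Gadgets.} Every node of a busy hub $H$ receives a \emph{target}, which is a non-hub adjacent to $H$. A \emph{gadget} of $H$ consists of two bundles of active wires such that, for some non-hubs $A$ and $B$ (possibly equal),
\begin{itemize}
\item the first bundle leads from nodes of $H$ with target $B$ to the cell $A$, and
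\item the second bundle leads from nodes of $H$ with target $A$ to the cell $B$.
\end{itemize}
We call the ends of the first bundle $x$ (in $H$) and $y$ (in $A$), and those of the second $x'$ (in $H$) and $y'$ (in $B$). We choose the targets and a family of pairwise disjoint gadgets so that the number $g_H$ of gadgets is as large as possible. Among the optimal choices, we take the lexicographically first.

\begin{myclaim}\label{cl:gadgets}
We have $g_H\ge w_H/(4Q)-2d^2D$.
\end{myclaim}

\begin{proof}
Let $\omega_A$ be the number of active wires between $H$ and the non-hub $A$, so that $\sum_A\omega_A=w_H$. Give each node of $H$ independently the target $B$ with probability $\omega_B/w_H$. Let $n_{BA}$ count the active wires from nodes of $H$ with target $B$ to $A$. Its mean $\mu_{BA}=\omega_A\omega_B/w_H$ is symmetric in $A$ and $B$. Its variance is at most $D\mu_{BA}$, since each node contributes at most $D$. By the Cauchy--Schwarz inequality,
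\[
\mathbb{E}\sum_{A,B}|n_{BA}-\mu_{BA}|
\le\sqrt{D/w_H}\,\Bigl(\sum_A\sqrt{\omega_A}\Bigr)^2
\le d\sqrt{Dw_H}\le\frac{w_H+d^2D}2 .
\]
Fix targets for which the sum is at most its expectation. For each unordered pair $\{A,B\}$, including those with $A=B$, form as many gadgets as possible. This leaves at most $|n_{BA}-n_{AB}|+2Q$ of the wires belonging to that pair unused. Hence
\[
2Qg_H\ge w_H-\frac{w_H+d^2D}{2}-2Qd^2,
\]
and the claim follows.
\end{proof}

\noindent
\textbf{Step 3: Expansion.} Cut the wires of each gadget and insert the function $X$, which does not change the value of the network. Now write $X=U+V$ in every gadget and multiply out. We obtain one term for each map $\sigma$ from the gadgets to $\{U,V\}$.

\medskip\noindent
\textbf{Step 4: Merging.} Fix $\sigma$. A busy hub \emph{moves} if $\sigma$ selects $V$ in more than half of its gadgets. In that case, each of its nodes is transferred to its target. Every other cell \emph{stays}, that is, it keeps its nodes. In particular, non-hubs always stay.

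It remains to place the tables of each gadget. If $H$ stays, then $x$ and $x'$ are in $H$, $y$ is in $A$, and $y'$ is in $B$. If $H$ moves, then $x'$ and $y$ are in $A$, while $x$ and $y'$ are in $B$. There are four cases.
\begin{itemize}
\item \emph{$H$ stays and $U$ is selected.} Split $U$ by Lemma~\ref{lem:split}(1). Put the table for $\{x,x'\}$ in $H$ and the table for $\{y,y'\}$ in $A$. We need $Q/2$ wires between $H$ and $A$, and $Q$ wires to bring $y'$ from $B$ to $A$. The total is $3Q/2$.
\item \emph{$H$ moves and $V$ is selected.} Split $V$ by Lemma~\ref{lem:split}(2). Put the table for $\{x,y'\}$ in $B$ and the table for $\{x',y\}$ in $A$. We need $2Q-1$ wires between $A$ and $B$.
\item \emph{$H$ stays and $V$ is selected.} Put $V$ in $H$. We need $2Q$ wires to bring in $y$ and $y'$.
\item \emph{$H$ moves and $U$ is selected.} Put $U$ in $A$. We need $2Q$ wires to bring in $x$ and $y'$.
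\end{itemize}
These wires are active. All wires outside gadgets keep their marks. Finally, merge the contents of each cell into one node; an empty cell becomes an isolated node with table $1$. The result is $N_\sigma$.

To make the lexicographic choices definite, we order wires by their endpoints. Parallel wires of $N_\sigma$ are ordered according to the first wire of $N$ from which they stem, and in a fixed way within one gadget.

\begin{lem}\label{lem:round}
We have $Z(N)=\sum_\sigma Z(N_\sigma)$. If $N$ has $a$ active wires and $k$ cells, then every $N_\sigma$ has at most
\[
(1-\delta)a+d^2Dk
\]
active wires, where $\delta=2^{-14}$, and it has no more passive wires than $N$.
\end{lem}

\begin{proof}
The identity holds by linearity, since splitting and merging preserve the value of each term. A wire outside the gadgets remains one wire or disappears, and a gadget replaces $2Q$ active wires with at most $2Q$. We count the savings.

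A non-hub $H$ saves its $i_H$ inner wires. A hub that is not busy saves $i_H\ge(i_H+w_H)/2$ wires. For a busy hub, at least half of its gadgets fall under one of the first two cases of Step~4, and each of these saves a wire. By Claim~\ref{cl:gadgets} and $w_H>i_H$, such a hub saves at least
\[
\frac{w_H}{8Q}-d^2D\ \ge\ \frac{i_H+w_H}{16Q}-d^2D
\]
wires. By Step~1, the sum of all $i_H$ and all $w_H$ is at least $a/2$. The total saving is thus at least $a/(32Q)-d^2Dk$, and $32Q=2^{14}$.
\end{proof}

Observe that $\delta$ does not depend on $d$ or $D$. This is what allows us to iterate, although both parameters grow quickly.

\subsubsection{Many Rounds}\label{sec:rounds}

Let $\eps>0$ be sufficiently small in terms of $K$ and $p$. Define
\[
J=\lceil\delta^{-1}\ln(6/\eps)\rceil,\qquad d_0=\lceil3J(12K+6)/\eps\rceil,\qquad r_0=1,\qquad D_0=3,
\]
and, for $j=1,\dots,J$,
\[
d_j=d_0^{\,3^{j-1}+1},\qquad
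r_j=r_{j-1}\lceil3Jd_j^2D_{j-1}/\eps\rceil,\qquad
D_j=(d_j+1)\,r_jD_{j-1}.
\]
We have $\log(r_jD_j)\le3\log(r_{j-1}D_{j-1})+O(3^j\log d_0)$ and $3^J=(1/\eps)^{O(1)}$. So all these numbers are at most $2^{(1/\eps)^{O(1)}}$, with an absolute constant in the exponent. None of them depends on the width $u$.

Let $N_0=N(W,\bar c)$, where $W$ has $m$ positions. The \emph{level-$j$ cells} are the consecutive intervals of $r_j$ positions, of which the last may be shorter. There are $k_j\le m/r_j+1$ of them, and each is a union of level-$(j-1)$ cells.

For $j\in[J]$, call a level-$j$ cell \emph{crowded} if edges of $W$ join it to more than $d_0$ other level-$j$ cells. A wire of $N_0$ is passive if one of its ends lies in a crowded cell of some level. All other wires are active.

\begin{myclaim}\label{cl:passive}
The network $N_0$ has at most $\eps(m+r_J)/3$ passive wires.
\end{myclaim}

\begin{proof}
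Contract the level-$j$ cells. The matching edges of one stack still do not cross, so they form an outerplanar graph and join at most $2k_j$ pairs of cells. Successor edges join at most $k_j$ pairs. Hence at most $(4K+2)k_j/d_0$ cells are crowded, and each of them meets at most $3r_j$ wires. Summing over $j$ gives at most $J(12K+6)(m+r_J)/d_0$ passive wires.
\end{proof}

For $j=1,\dots,J$, we now apply one round to $N_{j-1}$, using the level-$j$ cells. After a choice $\sigma_j$ for the gadgets of this round, we obtain a network $N_j$ whose nodes are the level-$j$ cells. It depends on $\sigma_1,\dots,\sigma_j$.

\begin{myclaim}\label{cl:degrees}
In round $j$, the assumptions of Section~\ref{sec:round} hold with $d=d_j$ and $D=D_{j-1}$.
\end{myclaim}

\begin{proof}
Let $G_j$ be the graph on the level-$j$ cells in which two distinct cells are joined if an active wire of $N_0$ joins them. For $j\ge1$, its degree is at most $d_0$. The natural map from $G_{j-1}$ to $G_j$ does not increase distances. We show by induction that the nodes of $N_j$ have at most $D_j$ wires, and that every active wire of $N_j$ joins cells at distance at most $3^j$ in $G_j$. This is clear for $j=0$.

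Assume it for $j-1$. Cells that are adjacent in round $j$ then have distance at most $3^{j-1}$ in $G_j$. So each cell is adjacent to at most $d_j$ others, as claimed.

In Step~4, each end of a wire remains in its cell or moves to an adjacent one, and the wires of a gadget run between $H$, $A$, and $B$. Thus the ends of an active wire of $N_j$ are at most three adjacencies apart, and their distance in $G_j$ is at most $3^j$. Moreover, the wires at a cell $C$ in $N_j$ stem from at least as many wires of $N_{j-1}$ that have an end in $C$ or in a cell adjacent to $C$. There are at most $(d_j+1)r_jD_{j-1}=D_j$ of those.
\end{proof}

Let $\alpha_j$ be the number of active wires of $N_j$. We have $\alpha_0\le2m$. By Lemma~\ref{lem:round} and the choice of $r_j$,
\[
\alpha_j\le(1-\delta)\alpha_{j-1}+\frac{\eps m}{3J}+d_j^2D_{j-1}.
\]
Since $2(1-\delta)^J\le\eps/3$, Claim~\ref{cl:passive} shows that, whatever the choices $\sigma_j$ are,
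\begin{equation}\label{eq:wires}
N_J\text{ has at most }\ \eps m+r_J+\sum_{j=1}^{J}d_j^2D_{j-1}\ \text{ wires.}
\end{equation}
Lemma~\ref{lem:round} also gives
\begin{equation}\label{eq:sum}
Z(N(W,\bar c))=\sum_{\sigma_1,\dots,\sigma_J}Z(N_J).
\end{equation}

\subsubsection{Spheres Keep Track of the Construction}

Consider $(W,\bar c)$, choices $\sigma_1,\dots,\sigma_J$, and an assignment of values to the wires of $N_J$. We record these data in a weighted labeling of $W$. The label of position $i$ contains the following.
\begin{enumerate}
\item[(a)] The pair $(c_i,z_i)$. If $i$ is the first position of a level-$J$ cell, then $z_i$ is the entry of the table of that node of $N_J$ under the assignment. Otherwise, $z_i=1$.
\item[(b)] The residue of $i$ modulo $r_J$.
\item[(c)] For each $j\in[J]$ such that $i$ is the first position of a level-$j$ cell: whether that cell is a hub in round $j$, and the values of $\sigma_j$ on its gadgets.
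\item[(d)] If $i$ is the first position of a level-$J$ cell: the concatenated values of the wires of $N_J$ that join it to later cells.
\end{enumerate}
Parts (a)--(c) are written in a self-delimiting code. We call a labeled word that arises in this way an \emph{annotation} of $(W,\bar c)$. Different data give different annotations. By \eqref{eq:sum},
\begin{equation}\label{eq:annot}
Z(N(W,\bar c))=\sum_{Y\text{ annotation of }(W,\bar c)}\wt(Y).
\end{equation}

\begin{myclaim}\label{cl:local}
There is a radius $R\le2^{(1/\eps)^{O(1)}}$, independent of $u$, with the following property. If every $R$-sphere of a labeled $K$-nested word $Y$ occurs in some annotation, then $Y$ is an annotation.
\end{myclaim}

\begin{proof}
We first show that the construction is local. Let $\Delta_j$ bound the distance in $W$ between two positions that lie in the same node of $N_j$ or in nodes joined by a wire. The ends of a wire of $N_j$ are linked by at most three wires of $N_{j-1}$, passing through at most four cells. We may thus take $\Delta_0=1$ and $\Delta_j=3\Delta_{j-1}+4r_j$.

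Given the residues (b), a node of $N_0$, with its table and the marks on its wires, is determined by a sphere of radius $R_0=O(r_J)$. Here we use Lemma~\ref{lem:networks}(1). Now consider a node $C$ of $N_j$, with its table and its ordered and marked wires. Steps~2--4 determine it from the cells that are at most four wires of $N_{j-1}$ away from $C$. They use only the nodes of $N_{j-1}$ in these cells, their relative order, and the entries (c) of these cells for round $j$. By induction, $C$ is determined by a sphere of radius $R_j=R_{j-1}+O(\Delta_j)$.

A labeled word is an annotation if and only if it passes the following tests, in this order.
\begin{enumerate}
\item All labels have the prescribed format, with $|c_i|\le h$. The residues start at $1$ and increase by $1$ along successor edges.
\item For $j=1,\dots,J$ and each level-$j$ cell: the recorded status obeys the rule of Step~1, applied to the recorded statuses of the earlier adjacent cells. Also, the cell records exactly one choice for each of its gadgets.
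\item Each level-$J$ cell records exactly one value for each of its wires to later cells, and every $z_i$ is as prescribed in (a).
\end{enumerate}
Indeed, the second test forces the statuses of Step~1, by induction from left to right. Step~1 cannot be \emph{computed} locally, but in this way it is \emph{checked} locally.

Each single test is carried out at one position. It reconstructs the nodes it needs from the nearby labels and fails if these are malformed. Its outcome depends only on the sphere of radius $R=R_J+O(\Delta_J)$ around that position, and $R$ obeys the stated bound. If each $R$-sphere of $Y$ occurs in an annotation, where all tests succeed, then all tests succeed in $Y$.
\end{proof}

Let $\cS$ be the list of all $R$-spheres that occur in annotations. It depends on $M$, $p$, $h$, and $\eps$, but not on the input of $M$.

\subsubsection{Choosing the Parameters}

There is an absolute constant $b$ such that, for $\eps$ small enough in terms of $K$ and $p$, the integer $E=\lceil2^{(1/\eps)^b}\rceil$ bounds all of the following:
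\begin{itemize}
\item the radius $R$ and the degree $D_J$,
\item the additive term in \eqref{eq:wires}, and
\item the length of the encoding of one position of an annotation, apart from the $O(|c_i|)$ symbols for $c_i$ and the wire values (d).
\end{itemize}
So an annotation $Y$ with $m$ positions satisfies
\begin{equation}\label{eq:length}
|Y|\le Em+u(\eps m+E)+O(|\inp(Y)|).
\end{equation}

We set $c=1/(b+2)$. Suppose that $M$ runs in time $t=\lceil Cn^2g(n)\rceil$ for a constant $C\ge1$, and let $n$ be large. Put
\[
\eps=\frac{n^2}{16\kappa(K+1)t},\qquad
q=4K^2E,\qquad
h=\Bigl\lceil\frac{2(K+1)qt}{n^2}\Bigr\rceil,\qquad
u=\kappa h,
\]
and let $e=1^R\#1^K\#1^q\#\cS\#$. Then $1/\eps=\Theta(g(n))$ and $q\ge(R+1)K^2$. Both $q$ and $u$ are in $E^{O(1)}=n^{o(1)}$.

\medskip\noindent
\textbf{The description is short.} A sphere has at most $3^{R+1}$ positions, and a label in an annotation has length $E^{O(1)}$. Hence the codes in $\cS$ have length $2^{O(E)}$, and
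\[
|e|\le2^{2^{O(E)}}\le2^{2^{2^{(1/\eps)^{b+1}}}} .
\]
By the choice of $c$, we have $(1/\eps)^{b+1}=o(\log\log\log n)$. So $|e|\le n$ for large $n$.

\medskip\noindent
\textbf{The annotations are short.} Let $w\in\Sigma^n$, and let $Y$ be an annotation with $\inp(Y)=w\$$ and $m\le n^2/q$ positions. Then $Em\le n^2/4$. As $h\le4(K+1)qt/n^2$, we also have
\[
u\eps m\le4\kappa(K+1)t\,\eps=n^2/4 .
\]
The remaining terms of \eqref{eq:length} are $O(n)$. Thus $|Y|\le n^2$ for large $n$.

\medskip\noindent
\textbf{The count is correct.} By Claim~\ref{cl:local} and the preceding paragraph, the words summed in $\Phi_e(w)$ are exactly the annotations of the pairs $(W,\bar c)$ with $m\le n^2/q$ and $c_1\cdots c_m=w\$$. By \eqref{eq:annot}, $\Phi_e(w)$ is the sum of $Z(N(W,\bar c))$ over these pairs. Since $h\le t$ for large $n$, we have
\[
(K+1)\lceil t/h\rceil\le2(K+1)t/h\le n^2/q .
\]
Lemma~\ref{lem:networks}(2) therefore yields $\Phi_e(w)\equiv\#M(w)\pmod p$.

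This concludes the proof of Proposition~\ref{prop:speedup}. \qed

\section{Open Problems}\label{sec:open}

We leave open whether $\NLIN$ is closed under complementation. This would be the counterpart, without visibility, of the non-complementation theorem of \cite{Bollig}. The complement of $\SPH$ is a natural candidate for a language outside $\NLIN$. Our argument excludes only machines of very small ambiguity, because the terms of \eqref{eq:sum} cancel and each of them must be counted with the right multiplicity.

We also do not know whether $\DLIN\neq\ULIN$. Neither the argument of \cite{PPST} nor ours seems to separate these two classes.

Finally, the factor $(\log\log\log n)^c$ is unlikely to be optimal. It comes from the growth of the cells over the rounds and from listing all admissible spheres explicitly. It would be interesting to know whether unambiguous machines need time $n(\log n)^{\Omega(1)}$ for some language in $\NLIN$.

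\begin{thebibliography}{99}

\bibitem{AM04}
R.~Alur and P.~Madhusudan.
Visibly pushdown languages.
In \emph{Proceedings of STOC 2004}, pages 202--211, 2004.

\bibitem{AM06}
R.~Alur and P.~Madhusudan.
Adding nesting structure to words.
In \emph{Proceedings of DLT 2006}, volume 4036 of LNCS, pages 1--13, 2006.

\bibitem{Anthropic}
Anthropic.
Preprint on subexponential algorithms for satisfiability, October 2026.
Cited after \cite{Gaspers}.

\bibitem{Bollig}
B.~Bollig.
On the expressive power of 2-stack visibly pushdown automata.
\emph{Logical Methods in Computer Science}, 4(4:16):1--35, 2008.

\bibitem{BG}
R.~V. Book and S.~A. Greibach.
Quasi-realtime languages.
\emph{Mathematical Systems Theory}, 4:97--111, 1970.

\bibitem{DF}
Z.~Dong and X.~Fan.
Conditional and unconditional superlinear gate lower bounds for the quantum Fourier transform.
arXiv:2612.20597, 2026.

\bibitem{Feng}
P.~Feng.
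Arithmetic tensor geometry and the cost of sharing information.
arXiv:2612.21913, 2026.

\bibitem{Gaspers}
S.~Gaspers.
A refutation of \#ETH via Ring CSPs, and its algorithmic consequences.
arXiv:2612.34699, 2026.

\bibitem{HS}
J.~Hartmanis and R.~E. Stearns.
On the computational complexity of algorithms.
\emph{Transactions of the American Mathematical Society}, 117:285--306, 1965.

\bibitem{LMP}
S.~La~Torre, P.~Madhusudan, and G.~Parlato.
A robust class of context-sensitive languages.
In \emph{Proceedings of LICS 2007}, pages 161--170, 2007.

\bibitem{OpenAI}
OpenAI.
The Exponential Time Hypothesis is false.
Preprint, github.com/openai/math, October 2026.

\bibitem{Parikh}
R.~J. Parikh.
On context-free languages.
\emph{Journal of the ACM}, 13(4):570--581, 1966.

\bibitem{PPST}
W.~J. Paul, N.~Pippenger, E.~Szemer\'edi, and W.~T. Trotter.
On determinism versus non-determinism and related problems.
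In \emph{Proceedings of FOCS 1983}, pages 429--438, 1983.

\bibitem{Santhanam}
R.~Santhanam.
On separators, segregators and time versus space.
In \emph{Proceedings of CCC 2001}, pages 286--294, 2001.

\bibitem{SS}
C.~Strassle and B.~Subercaseaux.
Simulating nondeterministic Turing machines in subexponential deterministic time.
arXiv:2611.11832, 2026.

\bibitem{Valiant}
L.~G. Valiant.
Relative complexity of checking and evaluating.
\emph{Information Processing Letters}, 5(1):20--23, 1976.

\end{thebibliography}
\end{document}
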